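\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title{On the extension of the Calabi flow\\ ---one-sided curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we show that a lower bound on the scalar curvature does not prevent finite time singularities of the Calabi flow, which answers a question of Chen and Cheng. For every compact K\"ahler manifold $(M,\omega)$ of complex dimension ten and every $\eps>0$, we construct a Calabi flow in $[\omega]$ which becomes singular in finite time while its scalar curvature stays above $R(\omega)-\eps$. In particular, there are singular Calabi flows of positive scalar curvature in every dimension $n\geq10$. In the other direction, we prove that a $U(n)$-invariant Calabi flow on $\CP^n$ extends as long as its Ricci curvature is bounded above. The first result uses the self-similar solution found by OpenAI \cite{OAI}.
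\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies which curvature bounds allow one to continue the Calabi flow
\begin{equation}\label{flow}
\partial_t\omega_t=\ddb R(\omega_t)
\end{equation}
on a compact K\"ahler manifold. Here $R(\omega)=tr_\omega Ric(\omega)$. We are concerned with bounds on one side only.

We first recall some history. E. Calabi \cite{Calabi} introduced the flow as a way of finding constant scalar curvature K\"ahler (cscK) metrics. It exists for all time on Riemann surfaces, by Chru\'sciel \cite{Chr}. In general dimension, Chen and He \cite{CH} proved short time existence and uniqueness, and showed that the flow continues under a two-sided Ricci bound. The a priori estimates of Chen and Cheng gave the following criterion.

\begin{thm}[Chen--Cheng \cite{CC}]\label{tCC}
If a Calabi flow on $[0,T)$, $T<\infty$, has uniformly bounded scalar curvature, then it extends smoothly past $T$.
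\end{thm}

Li, Zhang and Zheng \cite{LZZ} replaced the uniform bound by an $L^p$ bound with $p>n$. Chen had conjectured that the flow always exists for all time, and this has recently been decided in most dimensions. Chen, Li, Wang and Zheng \cite{CLWZ} proved it for surfaces. OpenAI \cite{OAI} disproved it with a $U(10)$-invariant example on $\CP^{10}$, and examples on $\CP^7$ due to Kitamura are reported in \cite{CLWZ}. Thus singularities do occur, and extension criteria tell us what they must look like. Directly after Theorem \ref{tCC}, and motivated by the compactness theorem of Chen, Darvas and He \cite{CDH}, Chen and Cheng raised two questions. They regarded the second as the harder one.

\begin{ques}[\cite{CC}]\label{q}\
\begin{enumerate}
\item Does an upper bound on the Ricci curvature imply that the flow extends?
\item Does a one-sided bound on the scalar curvature imply that the flow extends?
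\end{enumerate}
\end{ques}

Our main result gives a negative answer to the second question.

\begin{thm}\label{tmain}
Let $(M,\omega)$ be a compact K\"ahler manifold of complex dimension $10$. For any $p\in M$ and $\eps>0$, there is a smooth Calabi flow $\omega_t\in[\omega]$, $0\leq t<T<\infty$, such that
\begin{enumerate}
\item $R(\omega_t)\geq R(\omega)-\eps$ on $M\times[0,T)$;
\item $R(\omega_t)(p)=S_0(T-t)^{-1/2}+O(1)$ as $t\to T$, where $S_0=13.52\ldots$ is an absolute constant.
\end{enumerate}
\end{thm}

\begin{cor}\label{cmain}
For every $n\geq10$, there is a Calabi flow on $\CP^{10}\times\CP^{n-10}$ which has positive scalar curvature and becomes singular in finite time.
\end{cor}

\begin{rem}
One cannot take $\eps=0$ in Theorem \ref{tmain}. If $\omega$ is cscK, then $R(\omega)$ is the average of $R(\omega_t)$, so $R(\omega_t)\geq R(\omega)$ forces the flow to be stationary. In such a class, no constant lower bound smaller than the average excludes singularities.
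\end{rem}

For the first question we get the opposite answer, within the symmetry class of the example in \cite{OAI}.

\begin{thm}\label{tric}
Let $\omega_t$, $0\leq t<T<\infty$, be a $U(n)$-invariant Calabi flow on $\CP^n$, $n\geq2$. If $Ric(\omega_t)\leq A\omega_t$ for a constant $A$, then the flow extends smoothly past $T$.
\end{thm}

Let us say what is taken from earlier work. The existence of the self-similar profile, and the values of its two parameters, are a computer-assisted theorem of \cite{OAI}, stated below as Theorem \ref{tOAI}. Our linear theory also follows the plan of \cite{OAI}: a spectral splitting for the ancient linearized equation, an $L^2$ bound integrable up to the singular time, and a patching with a forward solution. We carry out this plan without any symmetry, and with a weight that controls the scalar curvature uniformly. The main new point for Theorem \ref{tmain} is that the profile has positive scalar curvature \emph{everywhere}; a single negative value would give $\min R\to-\infty$. The profile equation is unstable when integrated from either end, and we get around this with a weighted energy identity in the spirit of Maz'ya's weighted positivity \cite{Maz}. Theorem \ref{tric} has a different source. An upper Ricci bound makes a certain slope monotone in the radius, and the flow is incompatible with this slope being nearly constant over a range of scales.

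These results fall short of a complete answer to Question \ref{q}. We do not know whether an upper bound on the scalar curvature suffices, nor whether Theorem \ref{tric} holds without symmetry. We also say nothing about the main remaining problem, long time existence in dimensions $3\leq n\leq6$.

The paper is organized as follows.

In section 2, we collect the formulas for $U(n)$-invariant metrics and describe the self-similar solution.

In section 3, we prove that this solution has positive scalar curvature.

In section 4, we transplant it to an arbitrary compact K\"ahler manifold of dimension ten.

In section 5, we prove Theorem \ref{tmain} and Corollary \ref{cmain}.

In section 6, we prove Theorem \ref{tric}.

\section{Preliminaries}

In this section, we fix notation and set up the model solution. Adding a function of $t$ to a potential does not change the metric, so we write the flow as $\partial_t\varphi=R(\omega+\ddb\varphi)$. With $\Delta=tr_\omega\ddb$, the linearization of $R$ is $-L$, where
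\begin{equation}\label{L}
Lv=\Delta^2v+R^{i\bar j}v_{i\bar j}.
\end{equation}
On space-time domains, $C^{0,\alpha}$ is the space of functions that are $\alpha$-H\"older in space and $\frac\alpha4$-H\"older in time. The $C^{4,\alpha}$ norm of $v$ is the sum of the $C^{0,\alpha}$ norms of $\partial_tv$ and of $\nabla^jv$, $0\leq j\leq4$.

\subsection{$U(n)$-invariant metrics}
The following formulas are standard; see \cite[Section 2]{OAI}. Let $\omega=\ddb\phi(\ell)$ on $\C^n\setminus\{0\}$, where $\ell=\log|z|^2$. Put
\[
x=\phi'(\ell),\qquad \phi''(\ell)=x\,a(x),\qquad D=x\frac{d}{dx}.
\]
The volume form pushes forward to a constant multiple of $x^{n-1}dx$. The $\ell$-derivative of $\log\det(\phi_{i\bar j})$ is $\rho=(D+n)(a-1)$. The eigenvalues of the Ricci form are $-\rho/x$, with multiplicity $n-1$, and $-\rho_x$. Hence
\begin{equation}\label{Rrad}
R=-x^{-1}(D+n-1)(D+n)(a-1).
\end{equation}
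The Legendre transform $u(x)=x\ell-\phi$ satisfies $u_{xx}=1/(xa)$, and along the flow $\partial_tu=-R$ at fixed $x$. Therefore
\begin{equation}\label{aflow}
\partial_t\frac1a=x^{-2}P(D)(a-1),\qquad P(D)=(D-2)(D-1)(D+n-1)(D+n).
\end{equation}
We will often use the operator
\begin{equation}\label{inv}
(D+k)^{-1}f(x)=\int_0^1s^{k-1}f(sx)\,ds.
\end{equation}
It preserves positivity and involves only the values of $f$ on $(0,x]$.

\subsection{The self-similar solution in dimension ten}
Until the end of section 5 we take $n=10$, and we set $Q(D)=(D-1)(D+9)(D+10)$. On functions of $y$, the symbol $D$ means $y\,d/dy$.

\begin{thm}[\cite{OAI}, Section 3]\label{tOAI}
There are $c>0$ and $G\in C^\infty([0,\infty))$, bounded above and below by positive constants, such that $G(0)=1$ and
\begin{equation}\label{prof}
Q(D)(G-1)=\frac{y^2}2\Big(\frac1G-m\Big),\qquad m=\frac1c.
\end{equation}
As a function of $y^{-2}$, $G$ extends smoothly to $y^{-2}=0$ with value $c$. Moreover,
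\begin{equation}\label{data}
|m-1.40068272|<10^{-8},\qquad |G'(0)+0.12291124|<10^{-8}.
\end{equation}
\end{thm}

The bounds (\ref{data}) are weaker forms of the enclosures given in \cite{OAI} for the shooting parameters $d=m-1$ and $k=4G'(0)/\sqrt{27}$. Define
\begin{equation}\label{S}
S(y)=-y^{-1}(D+9)(D+10)(G-1).
\end{equation}
Then $S$ is smooth on $[0,\infty)$, and $S_0:=S(0)=-110G'(0)\in(13.52,13.53)$. Also $yS\to90(1-c)>0$ as $y\to\infty$. Equation (\ref{prof}) says that
\begin{equation}\label{Sprime}
\frac{dS}{dy}=\frac12\Big(m-\frac1G\Big).
\end{equation}

To recover the flow, put
\[
\ell(y)=m\log y-\int_y^\infty\Big(\frac1{G(s)}-m\Big)\frac{ds}s,\qquad \Phi(y)=my-2S(y),
\]
so that $d\ell/dy=1/(yG)$ and $d\Phi/d\ell=y$. For $t<0$, define
\[
\phi_*(z,t)=\sqrt{-t}\,\Phi(y),\qquad\text{where }\ \ell(y)=\log|z|^2-\frac m2\log(-t),
\]
and let $\omega_*(t)=\ddb\phi_*$. Since $G(0)=1$, this is a smooth K\"ahler metric on $\C^{10}$. It has $x=\sqrt{-t}\,y$ and $a=G(y)$, and a direct calculation gives
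\begin{equation}\label{Rstar}
\partial_t\phi_*=\frac{S(y)}{\sqrt{-t}}=R(\omega_*).
\end{equation}
The smoothness of $G$ in $y^{-2}$ shows that $\phi_*=|z|^{2c}\,\Xi(-t|z|^{-4c})$ for $z\ne0$, with $\Xi$ smooth on $[0,\infty)$ and $\Xi(0)=m$. So $\omega_*$ is a smooth Calabi flow on
\[
\mathcal Z=\big(\C^{10}\times(-\infty,0]\big)\setminus\{(0,0)\},
\]
and its final slice is the cone $\omega_*(0)=\ddb\,(m|z|^{2c})$.

Let $\sigma_\lambda(z,t)=(\lambda^{1/c}z,\lambda^4t)$ and $r=(x^2-t)^{1/4}$. Then $\phi_*\circ\sigma_\lambda=\lambda^2\phi_*$ and $r\circ\sigma_\lambda=\lambda r$. The function $r$ is smooth and positive on $\mathcal Z$, and $\{r=1\}$ is compact. By scaling, with norms taken in $\omega_*(t)$,
\begin{equation}\label{geom}
r^{k}|\nabla^{k}\log r|+r^{k+1}|\nabla^{k-1}Rm|\leq C_k\quad(k\geq1),\qquad |\partial_t\omega_*|+|\partial_t\log r|\leq Cr^{-4}.
\end{equation}
For $t<0$ the metric $\omega_*(t)$ is complete and of bounded geometry, and
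\begin{equation}\label{vol}
\int_{\C^{10}}r^{-20-\gamma}\,\omega_*(t)^{10}=C_\gamma(-t)^{-\gamma/4}\qquad(\gamma>0).
\end{equation}

\section{The self-similar solution has positive scalar curvature}

The goal of this section is the following result.

\begin{thm}\label{tpos}
We have $S>0$ on $[0,\infty)$. Consequently $R(\omega_*)\geq c_*r^{-2}$ on $\mathcal Z$ for some $c_*>0$.
\end{thm}

We treat $[0,9]$ by barriers and $[9,\infty)$ by an energy estimate. Four explicit polynomial inequalities occur. To verify them, recall that on $[0,1]$ the values of $\sum_{k=0}^dp_k\xi^k$ are convex combinations of its \emph{Bernstein coefficients}
\[
\sum_{k=0}^i\binom ik\binom dk^{-1}p_k,\qquad 0\leq i\leq d.
\]
Other intervals are reduced to $[0,1]$ by an affine change of variable. All Bernstein coefficients below are listed with error less than $10^{-3}$.

\subsection{Barriers near the origin}

\begin{lem}\label{lin}
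We have $S>0$ on $[0,9]$. Moreover, $9S(9)<139$ and $0.105\leq G(9)\leq0.302$.
\end{lem}

\begin{proof}
Put $y=9\xi$. Integrating (\ref{prof}) from the origin gives
\begin{equation}\label{volt}
G=1-a_1\xi-a_2\xi^2+\mathcal K\Big(\frac1G-1\Big),\qquad \mathcal Kf=\frac{81}2\,Q(D)^{-1}(\xi^2f),
\end{equation}
where $a_1=-9G'(0)\in(1.106,1.107)$ and $a_2=81(m-1)/264\in(0.122,0.123)$. By (\ref{inv}), $\mathcal K$ preserves inequalities on any interval $[0,\xi_0]$. On monomials,
\[
\mathcal K\xi^j=\frac{81\,\xi^{j+2}}{2(j+1)(j+11)(j+12)}.
\]
Consider the polynomials
\begin{align*}
h_-&=1+\xi+\xi^2+9\xi^4-9\xi^6,\qquad\qquad h_+=1+2\xi+8\xi^4,\\
G_-&=1-1.107\xi-0.123\xi^2+0.129\xi^3+0.074\xi^4+0.303\xi^6-0.171\xi^8,\\
G_+&=1-1.106\xi-0.122\xi^2+0.26\xi^3+0.27\xi^6.
\end{align*}
Both $h_\pm$ are at least $1$ on $[0,1]$. By (\ref{volt}),
\begin{equation}\label{boot}
h_-\leq1/G\leq h_+\ \text{ on }[0,\xi_0]\quad\Longrightarrow\quad G_-\leq G\leq G_+\ \text{ on }[0,\xi_0].
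\end{equation}

We claim that $G_+h_-<1<G_-h_+$ on $(0,1]$. The polynomial $(G_-h_+-1)/\xi$ has degree $11$, and its Bernstein coefficients on $[0,1]$ are
\[
.893,\ .681,\ .466,\ .300,\ .206,\ .181,\ .195,\ .200,\ .139,\ .005,\ .065,\ .155.
\]
The polynomial $(1-G_+h_-)/\xi$ also has degree $11$. Its Bernstein coefficients on $[0,\frac12]$ and on $[\frac12,1]$ are, respectively,
\begin{gather*}
.106,\ .116,\ .131,\ .143,\ .148,\ .142,\ .127,\ .104,\ .078,\ .055,\ .039,\ .031;\\
.031,\ .024,\ .026,\ .039,\ .064,\ .096,\ .128,\ .145,\ .134,\ .088,\ .036,\ .094.
\end{gather*}
All of them are positive, which proves the claim.

Since $1<a_1<2$, we have $h_-<1/G<h_+$ for small $\xi>0$. Suppose one of these strict inequalities fails for the first time at $\xi_0\leq1$. Then (\ref{boot}) and the claim give $Gh_-<1<Gh_+$ at $\xi_0$, a contradiction. So both sides of (\ref{boot}) hold with $\xi_0=1$, and this gives the bounds for $G(9)$. By (\ref{Sprime}), on $[0,9]$ we have
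\[
0<13.52-\frac92\int_0^1(h_+-1)\,d\xi\leq S\leq13.53+\frac92(m-1)<15.4.\qedhere
\]
\end{proof}

\subsection{A weighted energy estimate}

We first choose a comparison function on $[9,\infty)$. Put $s=81/y^2\in(0,1]$ and
\[
\tilde G=c-\sum_{j=1}^6g_js^j.
\]
Here $g_1,\dots,g_5$ are chosen so that $G-\tilde G=O(s^6)$, and $g_6=1.15$. In analogy with (\ref{prof}) and (\ref{S}), define $\tilde h$ and $\tilde S$ by
\[
Q(D)(\tilde G-1)=\frac{y^2}2(\tilde h-m),\qquad \tilde S=-y^{-1}(D+9)(D+10)(\tilde G-1).
\]
Then $d\tilde S/dy=\frac12(m-\tilde h)$. The failure of $\tilde G$ to solve (\ref{prof}) is measured by the polynomial
\[
N(s)=\tilde G\tilde h-1.
\]

\begin{lem}\label{lcomp}
For $0<s\leq1$, we have
\[
\tilde G\geq0.2,\qquad |N|\leq1.2\,s^6,\qquad N\geq-\tfrac12,\qquad y\tilde S\geq64s^4.
\]
At $y=9$ we have $0.209<\tilde G<0.211$ and $71<y\tilde S<72$.
\end{lem}

\begin{proof}
We have $\tilde h=m+\sum_{j=1}^7h_js^j$, where
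\[
h_1=\tfrac{20}9(1-c),\qquad h_{j+1}=-\tfrac2{81}Q(-2j)g_j,
\]
and $-Q(-2j)=168,150,84,18,0,78$ for $j=1,\dots,6$. Since $G-\tilde G=O(s^6)$, equation (\ref{prof}) gives $N=O(s^6)$. This means that
\[
g_j=c^2h_j-c\sum_{0<i<j}g_ih_{j-i}\qquad(1\leq j\leq5).
\]
Starting from (\ref{data}), these recursions give, with errors less than $10^{-5}$,
\[
\begin{array}{c|rrrrrrr}
j&1&2&3&4&5&6&7\\\hline
g_j&.32402&.53803&.46059&-.69937&-1.26942&1.15&\\
h_j&.63569&1.34407&1.99270&.95529&-.31083&0&2.21481
\end{array}
\]
The Bernstein coefficients of $\tilde G$ are $.714,\ .660,\ .570,\ .421,\ .237,\ .300,\ .210$, which proves the statements about $\tilde G$. Write $N=s^6W$. With errors less than $10^{-4}$ in the coefficients,
\begin{align*}
W={}&-1.1949+3.6773s+1.0775s^2-2.4880s^3\\
&-2.5133s^4+1.9064s^5+2.8115s^6-2.5470s^7.
\end{align*}
Its Bernstein coefficients are
\[
-1.195,\ -.670,\ -.093,\ .464,\ .858,\ .966,\ 1.174,\ .730.
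\]
Hence $-1.2(1-s)\leq W\leq1.2$, and both bounds for $N$ follow. Finally,
\[
y\tilde S=90(1-c)+56g_1s+30g_2s^2+12g_3s^3+2g_4s^4+6.9s^6.
\]
The first four coefficients are positive, and the first five add up to a number between $64.1$ and $64.2$. This gives the remaining statements.
\end{proof}

Now we compare $G$ with $\tilde G$. Set
\[
q=G-\tilde G,\qquad \theta=\frac qG<1,\qquad \eta=\theta+N.
\]
Then
\begin{equation}\label{alg}
\tilde h-\frac1G=\frac\eta{\tilde G},\qquad q\Big(\tilde h-\frac1G\Big)=\frac{\theta\eta}{1-\theta}.
\end{equation}

\begin{lem}\label{len}
With $\eta_+=\max(\eta,0)$, we have $\displaystyle\int_9^\infty y^{20}\eta_+^2\,\frac{dy}y\leq72\cdot9^{18}$.
\end{lem}

\begin{proof}
Let $\zeta=y^9q$, and let primes denote $D$. The function $\zeta$ and its $D$-derivatives are $O(y^{-3})$ at infinity. Since $Q(D-9)=D^3-9D^2-10D$, subtracting the equations for $G$ and $\tilde G$ gives
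\[
\zeta'''-9\zeta''-10\zeta'=-\frac{y^{11}}2\Big(\tilde h-\frac1G\Big).
\]
Multiply by $\zeta$, integrate with respect to $dy/y$, and use (\ref{alg}). We obtain
\begin{equation}\label{energy}
9\int_9^\infty(\zeta')^2\frac{dy}y+\frac12\int_9^\infty y^{20}\frac{\theta\eta}{1-\theta}\frac{dy}y=B,
\end{equation}
where, with everything evaluated at $y=9$,
\[
B=\zeta\zeta''-\tfrac12(\zeta')^2-9\zeta\zeta'-5\zeta^2\leq\zeta(\zeta''+\zeta')+45\zeta^2.
\]
Note that $\zeta''+\zeta'=y^9(y\tilde S-yS)$. By Lemmas \ref{lin} and \ref{lcomp}, at $y=9$ we have $|q|\leq0.106$ and $|y\tilde S-yS|\leq72$. Therefore
\[
B\leq9^{18}\big(0.106\cdot72+45\cdot0.106^2\big)<9\cdot9^{18}.
\]

Next we claim that
\begin{equation}\label{pt}
\frac{\theta\eta}{1-\theta}\geq\frac12\eta_+^2-\frac12N^2.
\end{equation}
If $\eta\geq0$, the left side is at least $\theta\eta=\eta^2-N\eta$, which suffices. If $\eta<0$ and $\theta\leq0$, it is nonnegative. If $\eta<0<\theta$, then $\theta<-N\leq\frac12$ and $\theta\eta\geq-N^2/4$, so (\ref{pt}) holds again.

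Finally, by Lemma \ref{lcomp},
\[
\int_9^\infty y^{20}N^2\frac{dy}y\leq\frac{9^{20}}2\int_0^1 1.44\,s\,ds<30\cdot9^{18}.
\]
Inserting (\ref{pt}) in (\ref{energy}), we see that the integral in the lemma is at most $4B+30\cdot9^{18}<72\cdot9^{18}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tpos}]
By Lemma \ref{lin}, it is enough to consider $y_0\geq9$. Both $S$ and $\tilde S$ tend to zero at infinity. From (\ref{Sprime}), (\ref{alg}), the Cauchy--Schwarz inequality and Lemma \ref{len},
\[
\tilde S(y_0)-S(y_0)=\frac12\int_{y_0}^\infty\frac\eta{\tilde G}\,dy\leq\frac52\,\big(72\cdot9^{18}\big)^{1/2}\Big(\frac{y_0^{-18}}{18}\Big)^{1/2}=5\Big(\frac9{y_0}\Big)^9.
\]
On the other hand, Lemma \ref{lcomp} gives $\tilde S(y_0)\geq\frac{64}9(9/y_0)^9$. Hence $S(y_0)>0$. For the last statement, (\ref{Rstar}) gives $r^2R(\omega_*)=\sqrt{1+y^2}\,S(y)$. This function is positive and has a positive limit at infinity.
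\end{proof}

\section{Transplanting the singularity to a compact manifold}

Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $10$, and let $p\in M$. We call $\hat\omega=\omega+\ddb\psi$ a \emph{metric with a cone point at $p$} if $\psi\in C^0(M)\cap C^\infty(M\setminus\{p\})$, if $\hat\omega>0$ on $M\setminus\{p\}$, and if $\hat\omega=\omega_*(0)$ near $p$ in some holomorphic coordinates centered at $p$. In this section we prove the following.

\begin{thm}\label{tglue}
Let $\hat\omega$ be a metric with a cone point at $p$, let $B$ be any sufficiently small coordinate ball centered at $p$, and let $\eps>0$. For all small $T>0$, there is a smooth Calabi flow $\omega_t\in[\omega]$, $-T<t<0$, such that
\[
|R(\omega_t)-R(\omega_*(t))|\leq\eps\ \text{ on }B,\qquad |R(\omega_t)-R(\hat\omega)|\leq\eps\ \text{ on }M\setminus B.
\]
\end{thm}

No stability of $\omega_*$ is needed, because we do not prescribe the initial metric.

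\subsection{The linearized equation on $\C^{10}$}
Cover $\{1\leq r\leq2\}$ by finitely many cylinders $\mathcal Q_i$, each a ball times a time interval, which are open and relatively compact in $\mathcal Z$. For $k=0,4$, let $C^{k,\alpha}_\delta(\mathcal Z)$ be the space with norm
\[
\|v\|_{k,\alpha;\delta}=\sup_{j\in\mathbb Z}\max_i\,2^{-j\delta}\|v\circ\sigma_{2^j}\|_{C^{k,\alpha}(\mathcal Q_i)}.
\]
Let $L_*$ be the operator (\ref{L}) of $\omega_*(t)$.

\begin{prop}\label{pmodel}
There is $\delta\in(4,5)$ such that, for every $\alpha\in(0,1)$, the operator $\partial_t+L_*:C^{4,\alpha}_\delta(\mathcal Z)\to C^{0,\alpha}_{\delta-4}(\mathcal Z)$ has a bounded linear right inverse $\mathcal R_*$.
\end{prop}

\begin{proof}
For $t<0$, put $d\mu_t=r^{-30}\omega_*(t)^{10}$, and let $\|\cdot\|_t$ be the norm of $\mathcal H_t=L^2(d\mu_t)$. The map $v\mapsto\lambda^{-5}v\circ\sigma_\lambda$ is an isometry from $\mathcal H_{\lambda^4t}$ to $\mathcal H_t$, and it preserves solutions of $(\partial_t+L_*)v=0$.

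We first study the evolution for $-1\leq t\leq-\frac1{16}$. For compactly supported $v$, integration by parts, the Bochner formula and (\ref{geom}) give
\begin{align*}
\int vL_*v\,d\mu_t&\geq\int(\Delta v)^2d\mu_t-C\int|\nabla^2v|\big(r^{-1}|\nabla v|+r^{-2}|v|\big)d\mu_t,\\
\int|\nabla^2v|^2d\mu_t&\leq C\int\big((\Delta v)^2+r^{-2}|\nabla v|^2\big)d\mu_t,\\
\int r^{-2}|\nabla v|^2d\mu_t&\leq\gamma\int(\Delta v)^2d\mu_t+C_\gamma\int r^{-4}v^2d\mu_t\qquad(\gamma>0).
\end{align*}
Since $|\partial_td\mu_t|\leq Cr^{-4}d\mu_t$, there are $c_0,\Lambda>0$ with
\begin{equation}\label{garding}
2\int vL_*v\,d\mu_t-\int v^2\,\partial_td\mu_t\geq c_0\int\big(|\nabla^2v|^2+r^{-2}|\nabla v|^2\big)d\mu_t-\Lambda\int r^{-4}v^2d\mu_t.
\end{equation}
By Lions' theorem \cite[Chapter 3]{LM}, the Cauchy problems for $\partial_t+L_*$ and for $\partial_t+L_*+\Lambda r^{-4}$ are well posed in $\mathcal H_t$. Let $U$ and $U_0$ be their evolution operators from $t=-1$ to $t=-\frac1{16}$, regarded as operators on $\mathcal H_{-1}$ through the isometry above. By (\ref{garding}), $\|U_0\|\leq1$.

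The difference $U-U_0$ is compact. Indeed, solutions of $(\partial_t+L_*)v=0$ with $\|v(-1)\|_{-1}\leq1$ are bounded in $L^\infty_t\mathcal H_t$ and in $L^2_tW^{2,2}_{loc}$, and their time derivatives are bounded in $L^2_tW^{-2,2}_{loc}$. By the Aubin--Lions lemma they are precompact in $L^2_tL^2_{loc}$. Since $r^{-4}\to0$ at spatial infinity, the functions $r^{-4}v$ are precompact in $L^2_t\mathcal H_t$. Compactness now follows from Duhamel's formula.

By the analytic Fredholm theorem, the spectrum of $U$ outside the closed unit disc is discrete. We fix $\delta\in(4,5)$ such that the circle of radius $\beta=2^{5-\delta}>1$ does not meet the spectrum. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle.

Now let $\|f\|_{0,\alpha;\delta-4}\leq1$. By (\ref{vol}), $\|f(t)\|_t\leq C(-t)^{(\delta-9)/4}$. Put $t_j=-16^{-j}$ for $j\in\mathbb Z$, and identify $v(t_j)$ isometrically with $V_j\in\mathcal H_{-1}$. Solving $(\partial_t+L_*)v=f$ on each $[t_j,t_{j+1}]$ reduces the equation to
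\[
V_{j+1}=UV_j+F_j,\qquad \|F_j\|\leq C\int_{t_j}^{t_{j+1}}\|f(t)\|_t\,dt\leq C\beta^j,
\]
where $F_j$ depends linearly on $f$. We take the solution
\[
V_j=\sum_{i<j}U^{j-1-i}\Pi_-F_i-\sum_{i\geq j}U^{j-1-i}\Pi_+F_i,
\]
where negative powers of $U$ act on the range of $\Pi_+$. Both series converge geometrically, and $\|V_j\|\leq C\beta^j$. This defines a weak solution $v=\mathcal R_*f$ for all $t<0$, with
\begin{equation}\label{L2}
\|v(t)\|_t\leq C(-t)^{(\delta-5)/4}.
\end{equation}

Since $\delta>4$, the right side of (\ref{L2}) is square integrable up to $t=0$. So $v$ is bounded in $L^2$ on a neighborhood in $\mathcal Z$ of each $\overline{\mathcal Q_i}$. Interior parabolic Schauder estimates \cite{Eid} use only earlier times, so they hold up to $t=0$, and they bound $v$ in $C^{4,\alpha}(\mathcal Q_i)$. The functions $2^{-j\delta}v\circ\sigma_{2^j}$ satisfy (\ref{L2}) with the same constant, and their right hand sides have the same norm as $f$. Hence $\|v\|_{4,\alpha;\delta}\leq C$.
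\end{proof}

From now on we fix this $\delta$, and we fix $0<\alpha<c(\delta-4)$.

\subsection{The equation on $M$}
Write $B_j=\{|z|<j\epsilon_0\}$, where $B=B_6$, and assume that $\hat\omega=\omega_*(0)$ on $B_8\setminus\{p\}$. Let $0\leq\chi_j\leq1$ be a smooth function equal to $1$ on $B_j$, with compact support in $B_{j+1}$. For small $t\leq0$, define
\[
\varphi_0(t)=\psi+\chi_6\big(\phi_*(t)-\phi_*(0)\big)+(1-\chi_6)\,t\,R(\hat\omega),\qquad \tilde\omega_t=\omega+\ddb\varphi_0(t).
\]
If $\omega=\ddb\phi$ near $p$, then $\phi+\psi-\phi_*(0)$ is bounded and pluriharmonic off $p$, hence smooth. So for small $t<0$, $\varphi_0(t)$ is a smooth K\"ahler potential on $M$, and $\tilde\omega_t=\omega_*(t)$ on $B$. The error
\[
E=\partial_t\varphi_0-R(\tilde\omega_t)
\]
vanishes on $B$. Elsewhere it is smooth up to $t=0$, and it vanishes at $t=0$ by (\ref{Rstar}).

Let $\mathcal X_T$ be the space of functions on $(M\times[-T,0])\setminus\{(p,0)\}$ with norm
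\[
\|\chi_1v\|_{4,\alpha;\delta}+\|(1-\chi_1)v\|_{C^{4,\alpha}(M\times[-T,0])},
\]
where the first norm is restricted to $t\geq-T$. Define $\mathcal Y_T$ in the same way from $\|\cdot\|_{0,\alpha;\delta-4}$ and $C^{0,\alpha}$. Constants below do not depend on $T$. From the properties of $E$,
\begin{equation}\label{E}
\|E\|_{\mathcal Y_T}\leq CT^{1-\alpha/4}.
\end{equation}
Let $L$ be the operator (\ref{L}) of $\tilde\omega_t$.

\begin{lem}\label{lright}
For small $T$, the operator $\partial_t+L:\mathcal X_T\to\mathcal Y_T$ has a right inverse $\mathcal R$ with $\|\mathcal R\|\leq C$.
\end{lem}

\begin{proof}
Let $\|f\|_{\mathcal Y_T}\leq1$. Extend $\chi_4f$ to $\mathcal Z$ by making it independent of $t$ for $t\leq-T$. This extension is bounded in $C^{0,\alpha}_{\delta-4}(\mathcal Z)$. To see this, note that $r$ is comparable to $(|z|^{4c}-t)^{1/4}$, which increases as $t$ decreases. The norm bounds a function by $r^{\delta-4}$ and its Euclidean $\alpha$-H\"older quotient in $z$ by $r^{\delta-4-\alpha/c}$, and both exponents are positive.

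Put $v_1=\chi_5\mathcal R_*(\chi_4f)$. Since $L=L_*$ on $B_6$, the function
\[
f_1=f-(\partial_t+L)v_1=(1-\chi_4)f-[L,\chi_5]\mathcal R_*(\chi_4f)
\]
vanishes on $B_4$ and is bounded in $C^{0,\alpha}(M\times[-T,0])$.

The operator $L_0=(1-\chi_1)L+\chi_1\Delta_\omega^2$ is uniformly elliptic, has smooth coefficients up to $t=0$, and equals $L$ outside $B_2$. Solve $(\partial_t+L_0)w=f_1$ with $w(-T)=0$. Schauder theory gives $\|w\|_{C^{4,\alpha}}\leq C$. Since $w(-T)=0$, interpolation gives $\|\nabla^jw\|_{C^{0,\alpha}}\leq CT^{(1-\alpha)/4}$ for $j\leq3$. With $v_2=(1-\chi_3)w$, we get
\[
(\partial_t+L)(v_1+v_2)=f-[L,\chi_3]w.
\]
The commutator has order three and is supported away from $p$, so the last term has norm at most $CT^{(1-\alpha)/4}$ in $\mathcal Y_T$. Also $\|v_1+v_2\|_{\mathcal X_T}\leq C$. For small $T$, a Neumann series corrects $f\mapsto v_1+v_2$ to a right inverse.
\end{proof}

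\begin{proof}[Proof of Theorem \ref{tglue}]
Write $R(\tilde\omega_t+\ddb v)=R(\tilde\omega_t)-Lv+\mathcal N(v)$. The scalar curvature is a smooth function of the derivatives of orders two to four of the potential. At scale $r$, the relative size of $v$ is at most $Cr^{\delta-2}\|v\|_{\mathcal X_T}$, and $r$ is bounded on $B\times[-T,0]$. So for $v,v'$ in a fixed small ball of $\mathcal X_T$, the form $\tilde\omega_t+\ddb v$ is positive, and
\[
\|\mathcal N(v)-\mathcal N(v')\|_{\mathcal Y_T}\leq C\big(\|v\|_{\mathcal X_T}+\|v'\|_{\mathcal X_T}\big)\|v-v'\|_{\mathcal X_T}.
\]
By (\ref{E}) and Lemma \ref{lright}, for small $T$ the map $v\mapsto\mathcal R(\mathcal N(v)-E)$ is a contraction of a ball of radius $CT^{1-\alpha/4}$. Let $v$ be its fixed point. Then $\varphi=\varphi_0+v$ satisfies $\partial_t\varphi=R(\omega+\ddb\varphi)$, and it is smooth for $-T<t<0$ by parabolic regularity.

Put $\omega_t=\omega+\ddb\varphi$. Because $\delta>4$, the $\mathcal Y_T$ norm controls the supremum norm. Hence
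\[
|R(\omega_t)-R(\tilde\omega_t)|=|Lv-\mathcal N(v)|\leq CT^{1-\alpha/4}.
\]
We have $R(\tilde\omega_t)=R(\omega_*(t))$ on $B$, and $R(\tilde\omega_t)=R(\hat\omega)+O(T)$ outside $B$. The theorem follows.
\end{proof}

\section{A lower scalar curvature bound does not imply extension}

In this section, we prove Theorem \ref{tmain}. It remains to insert a cone point while lowering the scalar curvature by at most $\eps$. This is possible because $c<1$.

\begin{lem}\label{lcone}
For any $p\in M$ and $\eps>0$, there is a metric $\hat\omega$ with a cone point at $p$ such that $R(\hat\omega)\geq R(\omega)-\eps$ on $M\setminus\{p\}$.
\end{lem}

\begin{proof}
Choose a smooth function $\kappa:(0,\infty)\to(0,1]$ with $\kappa=1$ on $(0,1]$ and $\kappa=x^{-2}$ on $[2,\infty)$. Put
\[
a=1-90(1-c)(D+9)^{-1}(D+10)^{-1}\kappa.
\]
Then $c\leq a<1$, $a=c$ on $(0,1]$, and $D^k(1-a)=O(x^{-2})$ at infinity for all $k\geq0$. This function defines an invariant metric $\ddb\Psi$ on $\C^{10}\setminus\{0\}$. By (\ref{Rrad}), its scalar curvature is $90(1-c)\kappa/x>0$. Normalize so that $\ell-\log x\to0$ and $\Psi-x\to0$ at infinity. Then
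\[
\partial^k(\Psi-|z|^2)=O(|z|^{-2-k})\qquad(|z|\to\infty).
\]
Near the origin, $\Psi$ is a positive multiple of $|z|^{2c}$ plus a constant. Let $\Psi_\lambda(z)=\lambda^2\Psi(z/\lambda)$.

Take holomorphic normal coordinates on $\{|z|<3r_0\}$, with $r_0$ small, in which $\omega=\ddb(|z|^2+\vartheta)$ and $\vartheta=O(|z|^4)$. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\hat\omega=\omega+\ddb\Big(\chi\big(|z|/r_0\big)(\Psi_\lambda-|z|^2)-\chi\big(|z|/\lambda\big)\vartheta\Big).
\]
Near $p$ this is $\ddb\Psi_\lambda$, which becomes $\omega_*(0)$ after a dilation of the coordinates. We choose $K\geq2$ large and then $\lambda$ small, and we consider three regions. In each of them $\hat\omega$ is a small perturbation of a K\"ahler metric, so it is positive.

On $\{0<|z|\leq K\lambda\}$, the metric rescaled by $\lambda$ equals $\ddb\Psi$ for $|z|\leq1$, and differs from it by $O_K(\lambda^2)$ in $C^2$ for $1\leq|z|\leq K$. So $R(\hat\omega)\geq c_K\lambda^{-2}\geq\max R(\omega)$ there.

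On $\{K\lambda\leq|z|\leq r_0\}$, the matrix of $\hat\omega$ is $I+A_1+A_2$, where $I+A_1$ is that of $\ddb\Psi_\lambda$ and $I+A_2$ is that of $\omega$. After rescaling $|z|$ to $1$, the $2$-jets of $A_1$ and $A_2$ have sizes $O(\lambda^4|z|^{-4})$ and $O(|z|^2)$. The scalar curvature is a smooth function of the $2$-jet of the metric, and it vanishes at $I$. Therefore
\[
\big|R(\hat\omega)-R(\ddb\Psi_\lambda)-R(\omega)\big|\leq C|z|^{-2}\cdot\lambda^4|z|^{-4}\cdot|z|^2\leq CK^{-4}\leq\eps.
\]
Since $R(\ddb\Psi_\lambda)>0$, this gives the required bound.

On the rest of $M$, we have $R(\hat\omega)=R(\omega)+O(\lambda^4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
Take $\hat\omega$ from Lemma \ref{lcone}, with $\eps/2$ in place of $\eps$. By Theorem \ref{tpos}, if the ball $B$ and the time $T$ are small, then
\[
R(\omega_*)\geq c_*r^{-2}\geq\max_MR(\omega)\quad\text{on }B\times(-T,0).
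\]
Apply Theorem \ref{tglue} with this $B$ and with $\eps/2$. The resulting flow satisfies $R(\omega_t)\geq R(\omega)-\eps$ both on $B$ and outside $B$. By (\ref{Rstar}), $R(\omega_t)(p)=S_0(-t)^{-1/2}+O(1)$. To finish, start the flow at time $-T/2$ and translate time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmain}]
Apply Theorem \ref{tmain} to the Fubini--Study metric on $\CP^{10}$, with $\eps$ less than its scalar curvature. The product of the resulting flow with a fixed Fubini--Study metric on $\CP^{n-10}$ solves (\ref{flow}). Its scalar curvature is positive, and it becomes unbounded in finite time.
\end{proof}

\section{An upper Ricci bound implies extension of invariant flows}

In this section, we prove Theorem \ref{tric}. After scaling, we may assume that $x$ ranges over $[0,1]$. Write
\[
xa=x(1-x)b,\qquad b=1+x(1-x)H.
\]
For a smooth metric, $H$ is smooth on $[0,1]$ and $b>0$. In particular $\rho(0)=0$ and $\rho(1)=-n-1$. In terms of $H$, equations (\ref{Rrad}) and (\ref{aflow}) read
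\begin{equation}\label{Heq}
R=n(n+1)-x^{1-n}\big(x^{n+1}(1-x)^2H\big)_{xx},\qquad \partial_tH+b^2\mathcal AH=0,
\end{equation}
where $\mathcal AH=-R_{xx}$. We use the following fact from \cite[Section 2]{OAI}. Regard functions of $x$ as functions on the unit sphere of $\mathbb R^{2n+4}\times\mathbb R^6$, with $x$ the squared norm of the first component. Then $\mathcal A$ is the restriction of the elliptic operator
\begin{equation}\label{sphere}
\big(-\tfrac14\Delta_{S}+n+3\big)\big(-\tfrac14\Delta_{S}+2n+4\big),
\end{equation}
where $\Delta_S$ is the Laplacian of the sphere. So our task is to control the coefficient $b$.

The Ricci bound gives $\rho_x\geq-A$. Thus $\rho+Ax$ is nondecreasing in $x$, with values in $[0,A]$. Define
\[
\nu=a-1+\frac{A}{n+1}x=(D+n)^{-1}(\rho+Ax).
\]
By (\ref{inv}), $\nu$ is nondecreasing in $x$, and
\begin{equation}\label{nu}
0\leq\nu\leq A,\qquad 0\leq D\nu(x)\leq\rho(x)+Ax\leq C\nu(2x)\quad(x\leq\tfrac12).
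\end{equation}
In this section, constants may depend on the flow but not on $t<T$. The key step is the next lemma, which rules out the formation of a cone point.

\begin{lem}\label{ldecay}
There are $\beta\in(0,\frac12]$ and $C$ such that $\nu(x,t)\leq Cx^\beta$ on $[0,1]\times[0,T)$.
\end{lem}

\begin{proof}
Fix a smooth function $\chi\geq0$ on $(0,\infty)$ which is positive exactly on $(1,2)$. Put $\chi^*=P(-D)(s^{-2}\chi)$, where $D=s\,d/ds$. Then
\[
\kappa_0:=\int\chi^*\frac{ds}s=2n(n-1)\int s^{-2}\chi\frac{ds}s>0.
\]
Since $\chi^*$ is continuous and vanishes at $1$ and $2$, there is $C_1$ with $|\chi^*|\leq C_1\chi+\kappa_0/2$.

Let $\mathcal V(\lambda)=\sup_{t<T}\nu(\lambda,t)$. Fix $\lambda$ so small that $\lambda^2\leq T/2$ and $a\geq\frac12$ on $[0,2\lambda]$, which is possible because $\nu\geq0$. Put $V=\mathcal V(2\lambda)$ and
\[
e(t)=\int\chi(s)\Big(\frac1{a(\lambda s,t)}-\frac1{1+V}\Big)\frac{ds}s.
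\]
On $[\lambda,2\lambda]$ we have $0\leq V-\nu\leq V$ and $1+V-a=V-\nu+\frac A{n+1}x$. Using the monotonicity of $\nu$, we get
\begin{equation}\label{ebound}
0\leq C^{-1}\int\chi(s)\big(V-\nu(\lambda s,t)\big)\frac{ds}s\leq e(t)\leq C\big(V-\nu(\lambda,t)+\lambda\big).
\end{equation}
Since $P(1)=0$, equation (\ref{aflow}) reads $\partial_t(1/a)=x^{-2}P(D)\nu$. Integrating by parts,
\[
\lambda^2\frac{de}{dt}=\kappa_0V-\int\chi^*(s)\big(V-\nu(\lambda s,t)\big)\frac{ds}s\geq\frac{\kappa_0}2V-Ce.
\]
For $t\geq\lambda^2$, integrate this inequality over $[t-\lambda^2,t]$ and use $e(t-\lambda^2)\geq0$. We find $e(t)\geq c_1V$, with $c_1>0$ independent of $\lambda$ and $t$. By (\ref{ebound}), there is a fixed $\gamma\in(0,1)$ with $\nu(\lambda,t)\leq(1-\gamma)V+\lambda$. For $t\leq\lambda^2$, smoothness of the flow on $[0,T/2]$ gives $\nu(\lambda,t)\leq C\lambda$. Hence
\[
\mathcal V(\lambda)\leq(1-\gamma)\mathcal V(2\lambda)+C\lambda
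\]
for all small $\lambda$, and iteration proves the lemma.
\end{proof}

\begin{lem}\label{lb}
On $[0,1]\times[0,T)$, the function $b$ is uniformly H\"older continuous and lies between two positive constants.
\end{lem}

\begin{proof}
By Lemma \ref{ldecay} and (\ref{nu}), $|a-1|+|Da|\leq Cx^\beta$ on $[0,\frac12]$. So $b$ is bounded in $C^\beta[0,\frac12]$. The Calabi energy decreases along the flow \cite{Calabi}, so
\begin{equation}\label{Ca}
\int_0^1R^2x^{n-1}dx\leq C.
\end{equation}
Put $\Theta=xa$, so that $\Theta(1)=0$ and $\Theta_x(1)=-1$. By (\ref{Rrad}) and (\ref{Ca}), $\Theta$ is bounded in $W^{2,2}[x_0,1]\subset C^{1,1/2}[x_0,1]$ for every $x_0>0$. It follows that $b$ is bounded in $C^\beta[0,1]$. As $b(0)=b(1)=1$, there is $x_0>0$ such that $b\geq\frac12$ within distance $2x_0$ of the endpoints.

The Legendre transform $u$ is convex, and it is bounded in $L^2(x^{n-1}dx)$ by (\ref{Ca}) and $\partial_tu=-R$. So $u_x$ is bounded on $I=[x_0,1-x_0]$, and hence $\int_Idx/\Theta\leq C$. Suppose $\mu=\min_I\Theta$ is small. Then it is attained at a point $x_1\in[2x_0,1-2x_0]$, where $\Theta_x=0$. So $\Theta\leq\mu+C|x-x_1|^{3/2}$ on $I$, and $\int_Idx/\Theta\geq C^{-1}\mu^{-1/3}$. This bounds $\mu$, and therefore $b$, from below.

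It remains to prove H\"older continuity in time. Let $\eta_\lambda$ be a standard mollifier of width $\lambda$, supported in $[\lambda,1-\lambda]$. Since $1/b=x(1-x)u_{xx}$, the bound (\ref{Ca}) gives
\[
\Big|\frac d{dt}\int\frac{\eta_\lambda}b\,dx\Big|=\Big|\int\big(x(1-x)\eta_\lambda\big)_{xx}R\,dx\Big|\leq C\lambda^{-n-3}.
\]
Every $x\in[0,1]$ is within $3\lambda$ of the support of such a mollifier. Hence $|b(x,t)-b(x,t')|\leq C\lambda^\beta+C\lambda^{-n-3}|t-t'|$, and we take $\lambda=|t-t'|^{1/(n+3+\beta)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tric}]
By (\ref{Heq}), (\ref{sphere}) and Lemma \ref{lb}, $H$ solves a linear, uniformly parabolic equation on a closed manifold, with coefficients that are H\"older continuous up to time $T$. By Schauder theory, $H$ is bounded in $C^4$ of the sphere on $[0,T)$. In particular $H$, $x(1-x)H_x$ and $x^2(1-x)^2H_{xx}$ are bounded. By (\ref{Heq}) the scalar curvature is bounded, and the flow extends by Theorem \ref{tCC}.
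\end{proof}

\end{document}
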